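# Asymptotic speed of entanglement growth in random quantum circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a law of large numbers for the entanglement produced by a one-dimensional circuit of independent Haar or Clifford gates, at fixed local dimension $q$. There is a constant $v_E>0$ such that, starting from a product state, the von Neumann entropy at time $t$ is $v_Et+o(t)$ for a half-line and $\min(\ell\log q,2v_Et)+o(t)$ for an interval of length $\ell$. The constant is the minimum of a convex line tension, which governs the entanglement of the evolution operator. For these regions, this confirms the leading order of the conjectured membrane picture. The line tension is constructed with the almost subadditive method of Garet and Marchand.

*AMS subject classifications.* Primary 60K35, 81P42; secondary 37A30.

*Key words.* Random quantum circuit, entanglement velocity, line tension, almost subadditive ergodic theorem.

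## 1. Introduction

This paper determines the first-order growth of entanglement in a random quantum circuit on $\mathbb Z$. The circuit is a standard model of a chaotic quantum system with local interactions. Each site carries a copy of $\mathbb C^q$. At each unit of time, independent Haar-distributed unitary matrices act on pairs of neighboring sites, arranged in a brickwork pattern. The system starts from a product state, and one follows the von Neumann entropy $S_t(X)$ of a set $X$ of sites at time $t$.

We show that for every $q\ge2$ there is a constant $v_E>0$, the entanglement velocity, such that, in $L^1$ and uniformly in $\ell$,
$$S_t((-\infty,0])=v_Et+o(t),\qquad S_t([1,\ell])=\min(\ell\log q,\,2v_Et)+o(t).$$
An interval thus gains entropy at a constant rate until, to first order, it has reached the largest possible value.

These formulas were predicted by Nahum, Ruhman, Vijay and Haah [12]. They proposed that the entropy behaves like the cost of a cheapest cut through the circuit, much like a passage time in first-passage percolation. Jonay, Huse and Nahum [9] developed this into the membrane picture, where a cut of slope $v$ costs $\mathcal E(v)$ per unit of time and $v_E=\mathcal E(0)$; see the review [5].

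The picture has been derived for the logarithm of the rank and in the limit $q\to\infty$ [12], and Zhou and Nahum [17] computed corrections in $1/q$ with the replica method. Exact formulas are known for solvable states of dual-unitary circuits, where the velocity is maximal [1, 15]. For Haar gates and fixed $q$, one can compute the mean purity [13, 16]. This shows that the entropy is of linear order, but the mean purity is an annealed quantity attached to another entropy, and it is not expected to give $v_E$. To our knowledge, even the convergence of $\mathbb ES_t((-\infty,0])/t$ was open.

Limits of this kind usually come from Kingman's theorem [10]. Two obstacles appear here.

- The evolution does not start afresh, since the state at time $t$ is no longer a product state.
- Ranks are submultiplicative when circuits are composed, but there is no such deterministic inequality for the entropy.

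Garet and Marchand [7] met obstacles of the same nature for the contact process conditioned to survive. They replaced the hitting time by an *essential hitting time*, at which the process regenerates. They showed that this quantity is subadditive up to an error with uniformly bounded moments, proved an ergodic theorem that tolerates such errors, and then returned to the hitting time. The method was later used to count open paths in oriented percolation [6].

We follow their plan. The regenerating quantity is the entanglement of the evolution operator itself, which was proposed in [9] as a way to measure $\mathcal E$. We show that its Rényi entropies of order $\alpha<1$ are subadditive up to an error with a uniform exponential tail. The theorem of [7] then gives a line tension, and letting $\alpha$ increase to $1$ shows that the entanglement spectrum is flat on the exponential scale.

The return from the operator to the state requires a lower bound, for which we adapt two ideas from quantum information theory. One is the proof of strong subadditivity by Lin, Kim and Hsieh [11]. The other is the decomposition that Cheng, Gao and Berta [2] and Colomer and Winter [3] use to truncate several marginals separately.

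## 2. Model and results

### 2.1. Gates

Fix $q\ge2$. Each site of $\mathbb Z$ carries a *qudit*, that is, a copy of $\mathbb C^q$. The Pauli matrices are the $q^2$ products $\mathsf X^a\mathsf Z^b$ of powers of the shift and clock matrices. A *string* is a tensor product of Pauli matrices that differs from the identity on a finite set, its support.

The strings supported in a finite set $\Lambda$ form an orthonormal basis for $\langle A,B\rangle=q^{-|\Lambda|}\operatorname{Tr}A^*B$. If $P$ is uniform among them, then
$$\mathbb E[P^*AP]=q^{-|\Lambda|}\operatorname{Tr}(A)\,\mathrm{Id}.\tag{1}$$

Let $\mathbb G$ be either $U(q^2)$ or, when $q$ is prime, the Clifford group of two qudits. In both cases $\mathbb G$ contains the strings and the swap. Its Haar measure is a 2-design: moments of degree two in the entries and two in their conjugates are those of $U(q^2)$ [8].

For $j\ge1$, layer $j$ consists of one gate on each bond $\{x,x+1\}$ with $x\equiv j\pmod 2$. The gates are independent and Haar-distributed on $\mathbb G$. We denote by $U_{s,t}$ the result of applying layers $s+1,\dots,t$. Given a deterministic product state $\psi_0$, we set $\psi_t=U_{0,t}\psi_0$. We also set
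$$r=\frac{2q}{q^2+1}<1,\qquad v_B=\frac{q^2-1}{q^2+1}.$$
The number $v_B$ is the butterfly velocity of [13, 16].

All computations take place on a finite chain $[-L,L]$ with $L$ large; Section 2.4 shows that $L$ plays no role. An end site whose partner is missing receives an independent uniform Pauli matrix. Up to a phase, the law of each layer is then invariant under multiplication by a string on either side.

### 2.2. Regions and entropies

A *wall* of $X\subset\mathbb Z$ is a bond with exactly one end in $X$. A *region* is a set with a finite number $N(X)$ of walls. We write $H_x=(-\infty,x]$.

For a density matrix $\rho$ with nonzero eigenvalues $\lambda_i$, set
$$S_\alpha(\rho)=\frac1{1-\alpha}\log\sum_i\lambda_i^\alpha\quad(0\le\alpha<1),\qquad S_1(\rho)=-\sum_i\lambda_i\log\lambda_i .$$
Let $K(\rho)$ be a random variable which, given the gates, equals $-\log\lambda_i$ with probability $\lambda_i$. Its conditional mean is $S_1(\rho)$, and its conditional distribution function is
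$$w(\rho,a)=\sum_{i:\,\lambda_i\ge e^{-a}}\lambda_i .$$
We denote by $\rho_t(X)$ the marginal of $\psi_t$ on $X$, and we set $S_t(X)=S_1(\rho_t(X))$ and $K_t(X)=K(\rho_t(X))$.

### 2.3. Operator entanglement

Give each site an input qudit and an output qudit, and let $\Omega$ be the product over the sites of the vectors $q^{-1/2}\sum_ie_i\otimes e_i$. The map $A\mapsto(\mathrm{Id}\otimes A)\Omega$ is an isometry for $\langle\cdot,\cdot\rangle$.

For regions $T,X$ with $T\triangle X$ finite, let $\varrho_{s,t}(T,X)$ be the marginal of $(\mathrm{Id}\otimes U_{s,t})\Omega$ on the inputs in $T$ and the outputs in $X$. We set
$$K_{s,t}(T,X)=K(\varrho_{s,t}(T,X)),\qquad \sigma_\alpha(x,s;y,t)=S_\alpha(\varrho_{s,t}(H_x,H_y)).$$
The quantity $\sigma_\alpha$ plays the part of the essential hitting time. Unlike the increments of $S_t$, it depends only on the layers between $s$ and $t$.

### 2.4. Light cones and symmetries

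Consider the gates that straddle a wall of $X$, together with the gates in their causal past. All the other gates can be applied last, and each of them acts inside $X$ or inside $X^c$. Deleting them does not change the spectrum of $\varrho_{s,t}(T,X)$. The remaining gates lie within distance $\tau=t-s$ of the walls of $X$. This has the following consequences, which also hold for $\rho_t(X)$, with $s=0$ and $T=X$.

- The nonzero spectrum does not depend on $L$, once $L$ is large.
- The logarithm of the rank is $O(\tau N(X)+|T\triangle X|)$.
- *Splitting.* Suppose that $T$ and $X$ contain $[x-\tau,x+\tau+1]$. Then the nonzero spectrum for $(T,X)$ is the tensor product of those for $(T\cup H_x,X\cup H_x)$ and $(T\cup H_x^c,X\cup H_x^c)$. The corresponding variables $K$ therefore add.

Since the global states are pure, passing to complements preserves the nonzero spectrum. The law of the circuit is invariant under the reflection $x\mapsto1-x$. It is also invariant under translation by $(x,t)$ when $x+t$ is even, and this translation is ergodic if $t\ge1$.

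### 2.5. Organization of the paper and results

Section 3 collects deterministic inequalities for entanglement spectra. In Section 4, we control the subadditivity defect of $\sigma_\alpha$.

**Theorem 1.** *Let $0<\alpha<1$. For all sites $x_0,\dots,x_k$ and times $t_0<\dots<t_k$,*
$$\mathbb E\exp\Big((1-\alpha)\Big[\sigma_\alpha(x_0,t_0;x_k,t_k)-\sum_{i=1}^k\sigma_\alpha(x_{i-1},t_{i-1};x_i,t_i)\Big]\Big)\le1.\tag{2}$$
*Moreover, for all $x$ and $t\ge1$,*
$$\mathbb E\exp\big((1-\alpha)[S_\alpha(\rho_t(H_x))-\sigma_\alpha(x,0;x,t)]\big)\le1.\tag{3}$$

The bound depends neither on the points nor on their number. In Section 5, we deduce that the line tension exists.

**Theorem 2 (Line tension).** *For $0<\alpha\le1$, there is an even convex function $\mathcal E_\alpha$ such that, for every $v\in\mathbb R$,*
$$\frac1t\,\sigma_\alpha(0,0;\lfloor vt\rfloor,t)\longrightarrow\mathcal E_\alpha(v)$$
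*in $L^1$, and almost surely if $\alpha<1$. As $\alpha\uparrow1$, $\mathcal E_\alpha$ decreases to $\mathcal E:=\mathcal E_1$. We have $\mathcal E(v)\ge|v|\log q$, with equality if and only if $|v|\ge v_B$. The number $v_E:=\mathcal E(0)=\min\mathcal E$ satisfies*
$$\log(1/r)\le v_E\le v_B\log q .$$

Our main result is proved in Section 6.

**Theorem 3 (Entanglement velocity).** *For every product state $\psi_0$, as $t\to\infty$,*
$$\mathbb E\,|S_t(H_0)-v_Et|=o(t),\qquad \sup_{\ell\ge1}\mathbb E\,\big|S_t([1,\ell])-\min(\ell\log q,2v_Et)\big|=o(t).$$
*The same statements hold with $K_t$ in place of $S_t$.*

The version for $K_t$ is an equipartition property. For instance, nearly all the weight of $\rho_t(H_0)$ is carried by eigenvalues of size $e^{-v_Et+o(t)}$. We do not compute $v_E$, and we do not address the fluctuation exponents predicted in [12].

The proofs use two second-moment estimates. They are established in Section 7, which does not depend on Sections 3–6.

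**Proposition 4.**

(a) *Start from the region $X$ and run through the layers $t,t-1,\dots,s+1$. Whenever a gate straddles a wall of the current region, toss a fair coin, and accordingly put both of its sites inside the region or both outside. Let $R$ be the final region, $\mathcal N$ the number of tosses and $\mathbf E$ the average over the coins. Then*
$$\mathbb E\operatorname{Tr}\varrho_{s,t}(T,X)^2=\mathbf E\big[r^{\mathcal N}q^{-|R\triangle T|}\big],\qquad \mathcal N\ge\max\big(|R\triangle X|,\,(t-s-1)N(R)\big).\tag{4}$$

(b) *Let $W$ be a product of $s$ consecutive layers. For a string $P$, write $W^*PW=\sum_{P'}g(P,P')P'$. The variables $g(P,P')$ are pairwise orthogonal in $L^2$.*

*Moreover, for all $C,\delta>0$ there is an integer $m$ such that the following holds for large $s$. Let $\Lambda$ be an interval of at most $Cs$ sites, divided into $m$ consecutive blocks of equal length. Let $[P]$ be the union of the blocks that meet the support of $P$. Then, for all $P,P'$ supported in $\Lambda$,*
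$$\mathbb E|g(P,P')|^2\le e^{\delta s}\,q^{-2\max(|[P]|,\,|[P']|)}.\tag{5}$$

## 3. Properties of the entanglement spectrum

In this section, $\psi$ is a unit vector on finitely many qudits, and $\rho_Z$ is its marginal on a set $Z$ of qudits.

### 3.1. First properties

Let $F_Z(m)$ be the sum of the $m$ largest eigenvalues of $\rho_Z$. By the Eckart–Young theorem,
$$1-F_Z(m)=\min\{\|\psi-\phi\|^2:\ \phi\text{ has Schmidt rank at most }m\text{ between }Z\text{ and }Z^c\}.\tag{6}$$

**Lemma 5.**

(i) *For $0\le\alpha<1$, we have $w(\rho,a)\le e^a\operatorname{Tr}\rho^2$ and $1-w(\rho,a)\le e^{(1-\alpha)(S_\alpha(\rho)-a)}$.*

(ii) *If $|Z\triangle Z'|=k$, then $\|\rho_Z\|\le q^k\|\rho_{Z'}\|$. Moreover, for $0\le\alpha\le1$ and $u>0$,*
$$S_\alpha(\rho_{Z'})\le S_\alpha(\rho_Z)+k\log q,\qquad w(\rho_Z,a)\le w(\rho_{Z'},a+k\log q+u)+e^{-u}.$$

*Proof.* Part (i) is the Markov inequality for $e^{-K}$ and $e^{(1-\alpha)K}$.

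Moving $k$ qudits multiplies a Schmidt rank by at most $q^k$, so (6) gives $F_Z(m)\le F_{Z'}(q^km)$. The case $m=1$ gives the bound on the norms. Since $F_{Z'}$ is concave, it also follows that the spectrum of $\rho_{Z'}$ majorizes that of $\rho_Z\otimes q^{-k}\mathrm{Id}_{q^k}$. This gives the bound on $S_\alpha$.

For the last inequality, take for $m\le e^a$ the number of eigenvalues of $\rho_Z$ that are at least $e^{-a}$. Then use $F_{Z'}(q^km)\le w(\rho_{Z'},a')+q^kme^{-a'}$ with $a'=a+k\log q+u$. ∎

The marginals $\varrho_{s,t}(\varnothing,X)$ and $\varrho_{s,t}(T,\varnothing)$ are maximally mixed. Counting sites in $[-L,L]$, the bound on the norms therefore gives
$$K_{s,t}(T,X)\ge\big||X|-|T|\big|\log q .\tag{7}$$

**Asymptotic notation.** From now on, regions, times and the product state $\psi_0$ are deterministic and may depend on a parameter $n\to\infty$. A region is *admissible* if its walls are bounded in number and lie within distance $O(n)$ of the origin. For a deterministic $a=a(n)$, we write
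$$K\gtrsim a\quad\text{if}\quad \mathbb P(K\le a-\varepsilon n)\to0\ \text{ for every }\varepsilon>0 .$$
We define $K\lesssim a$ symmetrically, and $K\approx a$ means that both hold. These relations can be checked along subsequences, so finitely many cases may always be treated separately.

By Lemma 5(ii), moving $k$ qudits changes such a bound by at most $k\log q$. If the logarithm of the rank is $O(n)$, then $K/n$ is uniformly integrable, by Lemma 5(i) with $\alpha=0$. In this case,
$$K\approx a\quad\Longrightarrow\quad \mathbb E|S_1-a|\le\mathbb E|K-a|=o(n).\tag{8}$$

### 3.2. Uncrossing

Strong subadditivity compares the means of four variables $K$. We need a version for their tails. The Cauchy–Schwarz step below is a form of the argument of [11].

**Lemma 6.** *For sets $Y,Z$ of qudits and real numbers $a,b,c,d$,*
$$w(\rho_Z,a)\le e^{(a+b-c-d)/2}+\sqrt{1-w(\rho_Y,b)}+\sqrt{w(\rho_{Y\cap Z},c)}+\sqrt{w(\rho_{Y\cup Z},d)}.$$
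*Consequently, if $K(\rho_Y)\lesssim b$, $K(\rho_{Y\cap Z})\gtrsim c$ and $K(\rho_{Y\cup Z})\gtrsim d$, then $K(\rho_Z)\gtrsim c+d-b$.*

*Proof.* Set $A=Y\cap Z$, $B=Z\setminus Y$ and $D=(Y\cup Z)^c$, so that $Z=A\cup B$ and $Y^c=B\cup D$. Consider the spectral projections
$$Q=\mathbf 1\{\rho_{AB}\ge e^{-a}\},\quad Q'=\mathbf 1\{\rho_{BD}\ge e^{-b}\},\quad \Pi_A=\mathbf 1\{\rho_A<e^{-c}\},\quad\Pi_D=\mathbf 1\{\rho_D<e^{-d}\}.$$
The three square roots in the statement are $\|\psi-Q'\psi\|$, $\|\psi-\Pi_A\psi\|$ and $\|\psi-\Pi_D\psi\|$. Their sum bounds the difference between $w(\rho_Z,a)=\langle\psi,Q\psi\rangle$ and
$$\langle\Pi_D\psi,QQ'\Pi_A\psi\rangle=\langle\psi,\mathsf M\mathsf N\psi\rangle,\qquad \mathsf M=Q\Pi_A,\quad \mathsf N=\Pi_DQ' .$$
Here we used that $\Pi_D$ commutes with $Q$, and $\Pi_A$ with $Q'$.

In an orthonormal basis of the space of $B$, the entries $\mathsf M_{ij}$ are operators on $A$ and the entries $\mathsf N_{jk}$ are operators on $D$. Since $Q\le e^a\rho_{AB}$,
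$$\sum_{i,j}\mathsf M_{ij}^*\mathsf M_{ij}=\Pi_A(\operatorname{Tr}_BQ)\Pi_A\le e^{a}\,\Pi_A\rho_A\Pi_A\le e^{a-c}.$$
In the same way, $\sum_{j,k}\mathsf N_{jk}\mathsf N_{jk}^*\le e^{b-d}$. Let $\psi_i$ be the components of $\psi$ in this basis. As $\mathsf M_{ij}$ and $\mathsf N_{jk}$ commute, the Cauchy–Schwarz inequality gives
$$|\langle\psi,\mathsf M\mathsf N\psi\rangle|=\Big|\sum_{i,j,k}\langle \mathsf N_{jk}^*\psi_i,\mathsf M_{ij}\psi_k\rangle\Big|\le e^{(b-d)/2}e^{(a-c)/2}.$$

For the consequence, apply the inequality at the levels $c+d-b-4\varepsilon n$, $b+\varepsilon n$, $c-\varepsilon n$ and $d-\varepsilon n$, and take expectations. ∎

## 4. Control of the subadditivity defect

Say that an operator is *split at $(x,y)$* if it equals $A'\otimes A''$, where $A'$ maps the qudits of $H_x$ to those of $H_y$, and $A''$ maps those of $H_x^c$ to those of $H_y^c$. These operators correspond to the product vectors for the cut $(H_x,H_y)$.

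Multiplying two Schmidt decompositions gives a sum of split operators, which need not be orthogonal. A random string inserted between the two factors restores orthogonality on average, and it does not change the law of the circuit.

*Proof of Theorem 1.* Fix two unitaries, with Schmidt decompositions
$$U_1=\sum_i\sqrt{\lambda_i}\,A_i,\qquad U_2=\sum_j\sqrt{\mu_j}\,B_j .$$
The $A_i$ are orthonormal and split at $(x_0,x_1)$. The $B_j$ are orthonormal and split at $(x_1,x_2)$. Let $P$ be a uniform string. Then
$$U_2PU_1=\sum_{i,j}\sqrt{\lambda_i\mu_j}\,B_jPA_i,$$
and each term is split at $(x_0,x_2)$. By (1),
$$\mathbb E_P\langle B_jPA_i,B_{j'}PA_{i'}\rangle=\delta_{ii'}\delta_{jj'}.$$

Let $(\kappa_l)$ be the decreasing rearrangement of $(\lambda_i\mu_j)$. Let $(\nu_l)$ be the squared Schmidt coefficients of $U_2PU_1$ at $(x_0,x_2)$, in decreasing order. Keep the $m$ terms with the largest $\lambda_i\mu_j$, and use their sum as a competitor in (6). We obtain
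$$\mathbb E_P\sum_{l>m}\nu_l\le\sum_{l>m}\kappa_l\qquad\text{for every }m.$$
Thus the probability vector $(\mathbb E_P\nu_l)$ majorizes $(\kappa_l)$. By concavity of $u\mapsto u^\alpha$,
$$\mathbb E_P\sum_l\nu_l^\alpha\le\sum_l(\mathbb E_P\nu_l)^\alpha\le\sum_i\lambda_i^\alpha\sum_j\mu_j^\alpha.\tag{9}$$

Now let $U_i=U_{t_{i-1},t_i}$. For $i\ge2$, replace $U_i$ by $U_iP_i$, where the $P_i$ are independent uniform strings. This preserves the joint law of the $U_i$, up to phases, and the Schmidt coefficients of each of them. Averaging over $P_k,\dots,P_2$ in this order, with (9), gives (2).

For (3), decompose $U_{0,t}=\sum_j\sqrt{\mu_j}B_j$ at $(x,x)$. The vectors $B_jP\psi_0$ are product vectors between $H_x$ and $H_x^c$, and by (1) they are orthonormal on average. The proof of (9) applies, with $(\lambda_i)$ reduced to the single value $1$. ∎

## 5. Asymptotic behavior of the operator entanglement

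### 5.1. The line tension

We use the following special case of Theorems 23 and 24 of [7].

**Theorem 7 (Garet and Marchand).** *Let $\theta$ preserve a probability measure, and let $(f_n)_{n\ge1}$ be nonnegative integrable functions. Assume that*
$$f_{n+p}\le f_n+f_p\circ\theta^n+r_{n,p},\qquad\sup_{n,p}\mathbb E[(r_{n,p}^+)^2]<\infty,$$
*and that, for every $k$, $\frac1n\big(f_{nk}-\sum_{i=0}^{n-1}f_k\circ\theta^{ik}\big)^+\to0$ almost surely. Then $f_n/n$ converges almost surely to a $\theta$-invariant limit.*

Fix $(x,t)$ with $t\ge1$ and $x+t$ even. Let $\theta$ be the corresponding translation, and set $f_n=\sigma_\alpha(0,0;nx,nt)$. By (2) and Jensen's inequality, $\mathbb E\sigma_\alpha(0,0;\cdot)$ is subadditive on the set of such pairs $(x,t)$ when $\alpha<1$. Letting $\alpha\uparrow1$, the same holds for $\alpha=1$. Hence, for $0<\alpha\le1$,
$$\gamma_\alpha(x,t):=\lim_n\frac{\mathbb Ef_n}n=\inf_n\frac{\mathbb Ef_n}n.\tag{10}$$
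Since $S_\alpha$ decreases to $S_1$ as $\alpha\uparrow1$, exchanging the two infima shows that $\gamma_\alpha$ decreases to $\gamma_1$.

Let $\alpha<1$. By (2), both errors in Theorem 7 exceed $u$ with probability at most $e^{-(1-\alpha)u}$. This gives the moment assumption and, with the Borel–Cantelli lemma, the almost sure one. The translation is ergodic and $f_n/n$ is bounded, so
$$\frac1n\sigma_\alpha(0,0;nx,nt)\longrightarrow\gamma_\alpha(x,t)\quad\text{almost surely and in }L^1.\tag{11}$$

By Lemma 5(ii), moving an endpoint by one site changes $\sigma_\alpha$ by at most $\log q$. Adding a layer changes it by at most $2\log q$, since one can first move the endpoint to a bond that carries no gate in this layer.

The function $\gamma_\alpha$ is therefore Lipschitz in $x$. It is also homogeneous, subadditive and, by reflection, even in $x$. It follows that $\gamma_\alpha(x,t)=t\,\mathcal E_\alpha(x/t)$, where $\mathcal E_\alpha$ is even, convex and $(\log q)$-Lipschitz on $\mathbb R$. Moreover, $\mathcal E_\alpha$ decreases to $\mathcal E=\mathcal E_1$.

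**Lemma 8.** *If $\tau=t-s\asymp n$ and $|y-x|=O(n)$, then*
$$K_{s,t}(H_x,H_y)\approx\tau\,\mathcal E\Big(\frac{y-x}\tau\Big).$$

*Proof.* First fix $(x,t)$ as in (10), and let $K=K_{0,nt}(H_0,H_{nx})$. Lemma 5(i) and (11) give $K\lesssim n\gamma_\alpha(x,t)$ for every $\alpha<1$, hence $K\lesssim n\gamma_1(x,t)$. By uniform integrability, $\mathbb E(K/n-\gamma_1)^+\to0$. But (10) gives $\mathbb EK\ge n\gamma_1$, so $\mathbb E|K/n-\gamma_1|\to0$.

In general, we may assume that $(y-x)/\tau$ converges. Move $x$ by at most one site so that $x+s$ is even, and translate $(x,s)$ to the origin. For any $\varepsilon>0$, the other endpoint is then within $O(1)$ layers and $\varepsilon n$ sites of a multiple of a fixed pair as above. Lemma 5(ii) concludes. ∎

*Proof of Theorem 2.* For $\alpha<1$, the convergence follows from (11) and the Lipschitz bounds. For $\alpha=1$, it follows from Lemma 8 and (8). Inequality (7) gives $\mathcal E(v)\ge|v|\log q$.

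Let $v\ge0$, $y=\lfloor vt\rfloor$ and $K=K_{0,t}(H_0,H_y)$. In (4), the single wall makes $t-1$ or $t$ steps from $y$; call $Y$ its final position. Write $q^{y-|Y|}=q^{y-Y}q^{-2Y^-}$, and distribute the factor $r^{\mathcal N}q^{y-Y}$ over the steps. This gives
$$\mathbb E\,e^{-(K-y\log q)}=\widetilde{\mathbf E}\big[q^{-2Y^-}\big],$$
where under $\widetilde{\mathbf E}$ the wall steps to the left with probability $q^2/(q^2+1)$. Its drift is $-v_B$.

If $v>v_B$, the right-hand side tends to $1$. Since $K\ge y\log q$, we get $K-y\log q\to0$ in probability, so $\mathcal E(v)=v\log q$. The case $v=v_B$ follows by continuity. If $v<v_B$, the right-hand side is exponentially small in $t$, and Jensen's inequality gives $\mathcal E(v)>v\log q$.

Finally, for $v=0$, (4) gives $\mathbb Ee^{-K}\le r^{t-1}$, whence $v_E\ge\log(1/r)$. Since $\mathcal E$ is even and convex, $v_E=\min\mathcal E\le\mathcal E(v_B)$. ∎

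### 5.2. Regions with several walls

In this subsection, $\tau=t-s\asymp n$, and we write $K(T,X)$ for $K_{s,t}(T,X)$. Call a region *left-infinite* if it differs from $H_0$ by a finite set. We first show that extra walls cannot bring the cost below $v_E\tau$.

**Lemma 9.** *If $T$ and $X$ are admissible and left-infinite, then $K(T,X)\gtrsim v_E\tau$.*

*Proof.* We use induction on $N=N(T)+N(X)\ge2$. The case $N=2$ follows from Lemma 8.

If $N>2$, one of the regions, say $T$, contains a site $x+1$ but not the site $x$. Then
$$N(T\cap H_x)+N(T\cup H_x)=N(T)-1,\qquad N(X\cap H_x)+N(X\cup H_x)\le N(X)+1 .$$
The pairs $(T\cap H_x,X\cap H_x)$ and $(T\cup H_x,X\cup H_x)$ consist of left-infinite regions. Each pair has at least two walls, hence at most $N-2$. By induction, both satisfy $K\gtrsim v_E\tau$.

Lemma 8 gives $K(H_x,H_x)\lesssim v_E\tau$. We conclude with Lemma 6, applied to $Y=(H_x,H_x)$ and $Z=(T,X)$. ∎

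A large finite region must pay nearly twice this cost.

**Lemma 10.** *There is $C_1=C_1(q)$ with the following property. If $M\ge C_1$, and if $T,X$ are admissible finite regions with $|X|\ge M\tau$, then*
$$K(T,X)\gtrsim(2v_E-C_1/M)\,\tau .$$

*Proof.* If $\mathbb E\operatorname{Tr}\varrho_{s,t}(T,X)^2\le e^{-2v_E\tau}$, Lemma 5(i) gives the result.

Otherwise, some outcome in (4) satisfies $\mathcal N+|R\triangle T|\le C_0\tau$, where $C_0=2\log q/\log(1/r)$. Here we used $1/q\le r$ and $v_E\le\log q$. For $\tau\ge2$, the finite region $R$ then has at most $2C_0$ walls, hence at most $C_0$ components, and
$$|R\triangle X|+|R\triangle T|\le C_0\tau .$$
If $M\ge16C_0$, the number of disjoint intervals of length $3\tau$ that fit in $R$ is at least $(M-C_0)/3-C_0\ge M/4$. One of them, say $I$, satisfies
$$|I\setminus X|+|I\setminus T|\le4C_0\tau/M .$$

By splitting at the middle of $I$, the variable $K(T\cup I,X\cup I)$ is a sum of two terms. After passing to complements in one of them, both correspond to admissible left-infinite regions. Lemma 9 gives $K(T\cup I,X\cup I)\gtrsim2v_E\tau$. By Lemma 5(ii), returning to $(T,X)$ costs at most $4C_0\tau\log q/M$. ∎

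## 6. From the operator to the state

### 6.1. The upper bound

**Lemma 11.** *Take $n=t$. For admissible half-lines, $K_t(H_x)\lesssim v_Et$. For admissible finite intervals, $K_t(X)\lesssim\min(|X|\log q,2v_Et)$.*

*Proof.* By (3), Theorem 2 and Lemma 5, we have $K_t(H_x)\lesssim\mathcal E_\alpha(0)t$ for each $\alpha<1$. Letting $\alpha\uparrow1$ gives the first claim.

Let $X=H_y\setminus H_x$. The bound by $|X|\log q$ is Lemma 5(i) with $\alpha=0$. For the other bound, consider the spectral projections of $\rho_t(H_x)$ and $\rho_t(H_y^c)$ on the eigenvalues that are at least $e^{-(v_E+\varepsilon)t}$. Their tensor product acts on $X^c$ and has rank at most $e^{2(v_E+\varepsilon)t}$. By the first claim, its weight in $\psi_t$ tends to $1$ in mean.

So the $\lfloor e^{2(v_E+\varepsilon)t}\rfloor$ largest eigenvalues of $\rho_t(X)$ have total weight tending to $1$. Among them, those below $e^{-(2v_E+3\varepsilon)t}$ contribute at most $e^{-\varepsilon t}$. ∎

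### 6.2. A gluing lemma

We now prove an inequality in the direction opposite to Theorem 1. Between a state and a piece of circuit, we sacrifice a band of layers, which puts the two in general position.

**Lemma 12.** *Let $t=u+s+\tau$ with $s\asymp n$ and $\tau\asymp n$, and let $X$ be an admissible finite region. Let $a,c:\{0,1,\dots\}\to\mathbb R$ and $h\in\mathbb R$ depend on $n$. Assume that, for every admissible finite region $T$,*
$$K_u(T)\gtrsim a(|T|),\qquad K_{u+s,t}(T,X)\gtrsim c(|T|),$$
*and that $h\le c(k)+|k-k'|\log q+a(k')$ for all $k,k'$. Then $K_t(X)\gtrsim h$.*

*Proof.* Fix $\varepsilon>0$, and set $W=U_{u,u+s}$ and $U=U_{u+s,t}$. Choose an interval $\Lambda$ of length $O(n)$ containing the $(s+\tau)$-neighborhood of $X$. After adding fewer than $m$ sites, we can divide it into a fixed number $m$ of equal blocks, so that (5) holds with the factor $e^{\varepsilon n}$. Each of the $2^m$ unions of blocks is admissible.

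Set $\omega=\rho_u(\Lambda)$ and $\varrho=\varrho_{u+s,t}(\Lambda,X)$. The objects $\omega$, $W$ and $\varrho$ are independent. Below, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace norm and the unnormalized Hilbert–Schmidt norm.

*A bilinear formula.* For a string $P$ supported in $\Lambda$, set
$$\hat\omega(P)=\operatorname{Tr}(P\omega),\qquad \hat\varrho(P)=\operatorname{Tr}_{\Lambda}\big[(\bar P\otimes\mathrm{Id})\varrho\big],$$
where the partial trace is over the inputs. If $O$ acts on $X$, the coefficient of $P$ in $U^*OU$ is $\operatorname{Tr}(O\hat\varrho(P))$. It vanishes unless $P$ is supported within distance $\tau$ of $X$. Therefore
$$\rho_t(X)=\mathcal B(\varrho,\omega):=\sum_{P,P'}g(P,P')\,\hat\omega(P')\,\hat\varrho(P),$$
where $P,P'$ run over the strings supported in $\Lambda$. The same formula defines $\mathcal B$ for arbitrary Hermitian arguments, and we claim that
$$\mathbb E_W\|\mathcal B(\varrho,\omega)\|_1\le\|\varrho\|_1\|\omega\|_1.\tag{12}$$

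By separating positive and negative parts, we may assume that the two arguments are density matrices. Extend $\omega$ by the maximally mixed state outside $\Lambda$, apply $W$, and let $\phi$ be the resulting marginal on $\Lambda$. Expanding $\phi$ in strings gives
$$\mathcal B(\varrho,\omega)=q^{|\Lambda|}\operatorname{Tr}_\Lambda\big[(\phi^{\top}\otimes\mathrm{Id})\varrho\big]\ge0 .$$
By (1), $\mathbb E_W\phi$ is maximally mixed. The mean trace of $\mathcal B(\varrho,\omega)$ is thus $1$, which proves (12).

*Truncation.* As in [2, 3], we truncate each marginal separately. For a block $B$, let $\mathcal D_B$ trace out $B$ and replace it by the maximally mixed state. For a union of blocks $T$, set
$$\Delta_T=\prod_{B\subset T}(\mathrm{id}-\mathcal D_B)\prod_{B\not\subset T}\mathcal D_B .$$
This is the projection on the span of the strings with $[P]=T$. Its norm for $\|\cdot\|_1$ is at most $2^m$, and $\sum_T\Delta_T=\mathrm{id}$.

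The operator $\Delta_T\omega$ depends only on the marginal $\omega_T$. Write $\omega_T=\omega_T'+\omega_T''$, where $\omega_T'$ keeps the eigenvalues below $e^{-a(|T|)+\varepsilon n}$. By assumption, $\mathbb E\|\omega_T''\|_1\to0$. Extend these operators by the maximally mixed state on $\Lambda\setminus T$, and set $\omega'=\sum_T\Delta_T\omega_T'$. Then $\|\omega'\|_1\le4^m$ and $\mathbb E\|\omega-\omega'\|_1\to0$. By Parseval's identity,
$$\sum_{[P']=T}|\hat\omega'(P')|^2\le q^{|T|}\|\omega_T'\|_2^2\le q^{|T|}e^{-a(|T|)+\varepsilon n}.$$

Perform the same construction on the inputs of $\varrho$, using the marginals $\varrho_{u+s,t}(T,X)$. It gives $\varrho'$ with $\|\varrho'\|_1\le4^m$, $\mathbb E\|\varrho-\varrho'\|_1\to0$ and
$$\sum_{[P]=T}\|\hat\varrho'(P)\|_2^2\le q^{|T|}e^{-c(|T|)+\varepsilon n}.$$
Set $\mathcal B'=\mathcal B(\varrho',\omega')$. By (12) and bilinearity, $\mathbb E\|\rho_t(X)-\mathcal B'\|_1\to0$.

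*Second moment.* By Proposition 4(b),
$$\begin{aligned}\mathbb E_W\|\mathcal B'\|_2^2&=\sum_{P,P'}\mathbb E|g(P,P')|^2\;|\hat\omega'(P')|^2\,\|\hat\varrho'(P)\|_2^2\\&\le e^{3\varepsilon n}\sum_{T,T'}q^{-||T|-|T'||}\,e^{-c(|T|)-a(|T'|)}\le4^me^{3\varepsilon n-h}.\end{aligned}$$
The spectral projection $\Pi$ of $\rho_t(X)$ on the eigenvalues that are at least $e^{-h+4\varepsilon n}$ has rank at most $e^{h-4\varepsilon n}$. Hence
$$\mathbb P(K_t(X)\le h-4\varepsilon n)=\mathbb E\operatorname{Tr}(\Pi\rho_t(X))\le\mathbb E\|\rho_t(X)-\mathcal B'\|_1+e^{(h-4\varepsilon n)/2}\,\mathbb E\|\mathcal B'\|_2 .$$
The last term is at most $2^me^{-\varepsilon n/2}$, so the right-hand side tends to $0$. ∎

### 6.3. The lower bound

**Lemma 13.** *Take $n=t$. For every admissible finite region $X$,*
$$K_t(X)\gtrsim\min(|X|\log q,\,2v_Et).$$

*Proof.* Fix an integer $J$ and a number $\beta\in(0,1)$. Fix $M\ge C_1$ such that $\kappa:=2v_E-C_1/M>0$. Set
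$$u_j=\lfloor jt/J\rfloor,\qquad\tau=\lfloor(1-\beta)t/J\rfloor,\qquad a_j(k)=\min\{(k-M\tau)\log q,\ j\kappa\tau\}.$$
We prove by induction on $j\le J$ that $K_{u_j}(X)\gtrsim a_j(|X|)$ for every admissible finite region $X$.

This is clear for $j=0$, and also whenever $|X|<M\tau$, because $K\ge0$. Assume that it holds for $j$, and let $|X|\ge M\tau$. We apply Lemma 12 with $u=u_j$ and $s=u_{j+1}-u_j-\tau\asymp t$. By Lemma 10 and (7), we may take
$$c(k)=\max\{\kappa\tau,\ (|X|-k)\log q\}.$$
Considering in turn the two terms in $a_j(k')$, we see that for all $k,k'$,
$$c(k)+|k-k'|\log q+a_j(k')\ge\min\{(|X|-M\tau)\log q,\ (j+1)\kappa\tau\}=a_{j+1}(|X|).$$
This completes the induction. For $j=J$, we obtain
$$K_t(X)\gtrsim\min\Big\{|X|\log q-\frac MJ\,t\log q,\ \ (1-\beta)\Big(2v_E-\frac{C_1}M\Big)t\Big\}.$$
Let $J\to\infty$, then $M\to\infty$ and $\beta\to0$. ∎

*Proof of Theorem 3.* Take $n=t$. Lemmas 11 and 13 give
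$$K_t(X)\approx\min(|X|\log q,2v_Et)\tag{13}$$
for every admissible finite interval.

Apply this to $X=[x+1,x+3t]$ with $x\in\{0,1\}$. The minimum is $2v_Et$, since $v_E\le\log q$. By splitting, $K_t(X)$ is the sum of two variables distributed as $K_t(H_x)$ and $K_t(H_{x+3t})$. Both are $\lesssim v_Et$ by Lemma 11, so $K_t(H_x)\approx v_Et$. The product state was allowed to depend on $t$, so by translation the same holds for any sequence $x=x(t)$.

Finally, let $\ell=\ell(t)$ be any sequence. If $\ell\le3t$, then (13) applies to $[1,\ell]$. If $\ell>3t$, splitting and the result for half-lines give $K_t([1,\ell])\approx2v_Et$. In all cases, the logarithm of the rank is $O(t)$, and (8) concludes. ∎

## 7. Uniform second-moment controls

We now prove Proposition 4. Both parts involve a region in which the two sites of each gate are made to agree, layer after layer. Such a move shifts a wall by one step, and possibly cancels it against another wall. Thus the number of walls never increases. Moreover, after the first layer, every wall is straddled by a gate of the next layer.

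### 7.1. The mean purity

*Proof of Proposition 4(a).* This computation is that of [13, 16]. On two copies of the system, let $\mathbb F_X$ exchange the two copies of the qudits in $X$. The purity of a marginal is the expectation of the corresponding exchange operator.

A gate $G$ on $\{x,x+1\}$ satisfies $[G^{\otimes2},\mathbb F_{\{x,x+1\}}]=0$. By the 2-design property, the average of $(G^{\otimes2})^*\,\mathbb F_{\{x\}}\,G^{\otimes2}$ is a combination of $\mathrm{Id}$ and $\mathbb F_{\{x,x+1\}}$. Taking traces against these two operators gives
$$\mathbb E\big[(G^{\otimes2})^*\,\mathbb F_{\{x\}}\,G^{\otimes2}\big]=\frac r2\big(\mathrm{Id}+\mathbb F_{\{x,x+1\}}\big),$$
and the same holds for $\mathbb F_{\{x+1\}}$.

Averaging the layers from the last one to the first thus turns $\mathbb F_X$ into $\mathbf E[r^{\mathcal N}\mathbb F_R]$. The marginal of $\Omega$ on the inputs in $T$ and the outputs in $R$ has purity $q^{-|R\triangle T|}$, which gives the identity in (4). Each toss changes one site, and each layer but the first requires at least $N(R)$ tosses. This gives the inequality. ∎

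### 7.2. The evolution of strings

The Markov chain on strings used below goes back to [14], and biased walks of walls of the same kind appear in [4].

*Proof of Proposition 4(b).* Multiplying $W$ on the left by a string $Q$ multiplies $g(P,P')$ by a character of $Q$ that determines $P$. On the right, one obtains a character that determines $P'$. Since the law of $W$ is invariant under both operations, the $g(P,P')$ are orthogonal.

It follows that $\pi(P,P')=\mathbb E|g(P,P')|^2$ is the product of the kernels of the $s$ layers. By the 2-design property, each gate acts as follows: the identity string on its two sites is unchanged, and any other string is replaced by a uniform nonidentity one. These kernels are symmetric, so reversing the order of the layers exchanges $P$ and $P'$. It is therefore enough to prove
$$\pi(P,P')\le e^{\delta s}q^{-2|[P']|}.$$
Set $\ell=|\Lambda|+2s\le(C+2)s$. All the regions below lie in the $s$-neighborhood of $\Lambda$, which has $\ell$ sites.

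*A signed expansion.* For a finite region $R$, let $\mathsf u_R$ be the uniform law on the strings supported in $R$. The uniform law on the nonidentity strings of a gate $e$ is $(q^4\mathsf u_e-\mathsf u_\varnothing)/(q^4-1)$. After one layer, the law of the chain is thus a signed combination of the $\mathsf u_R$, where the absolute values of the coefficients sum to at most $2^\ell$.

Each subsequent layer maps $\mathsf u_R$ to $\mathbf E[\mathsf u_{R'}]$, for a random region $R'$. Independently, each gate that straddles a wall of $R$ is put inside $R'$ with probability $q^2/(q^2+1)$, and outside otherwise. To check this, note that both descriptions give probability $q^{-2}$ to the identity on such a gate, and are uniform on the other strings.

Let $R_1,\dots,R_s$ be the resulting chain of regions. We have
$$\mathbf E\big[q^{-|R_{j+1}|}\mid R_j\big]=r^{N(R_j)}q^{-|R_j|}.$$
Hence $q^{-|R_j|}r^{-\sum_{i<j}N(R_i)}$ is a martingale, and its initial value is at most $1$. Since the number of walls does not increase,
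$$\mathbf P(N(R_s)>N_0)\le q^{\ell}r^{(s-1)N_0}.$$
We can thus choose $N_0$, depending only on $C$ and $q$, such that for $s\ge2$,
$$\pi(P,\cdot)=\sum_Rc(R)\,\mathsf u_R,\qquad\sum_{N(R)>N_0}|c(R)|\le q^{-2\ell}.\tag{14}$$

*The coefficients with few walls.* Let $\chi_x$ be $q^2/(q^2-1)$ times the indicator that a string is not the identity at $x$. For a finite region $R$, let $\chi_R$ be the product, over the endpoints $x$ of the walls of $R$, of $\chi_x$ if $x\in R$ and of $1-\chi_x$ otherwise. Then $|\chi_R|\le2^{N(R)}$.

The mean of $\chi_R$ under $\mathsf u_{R'}$ is $1$ if $R'$ agrees with $R$ at all these endpoints, and $0$ otherwise. In the first case, either $R'=R$ or $N(R')>N(R)$. Since $\pi(P,\cdot)$ is a probability measure, integrating $\chi_R$ in (14) gives
$$|c(R)|\le2^{N(R)}+\sum_{N(R')>N(R)}|c(R')| .$$
There are at most $(\ell+2)^{N_0}$ regions with at most $N_0$ walls. By (14) and downward induction on $N(R)$, we get $\sum_R|c(R)|\le\ell^{C_2}$, where $C_2$ depends only on $N_0$.

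*Conclusion.* We have $\mathsf u_R(P')=q^{-2|R|}$ if $R$ contains the support of $P'$, and $\mathsf u_R(P')=0$ otherwise. In the first case, every block of $[P']$ is contained in $R$ or contains a wall of $R$. If moreover $N(R)\le N_0$, then $|R|\ge|[P']|-N_0Cs/m$. With (14), this yields
$$\pi(P,P')\le\big(1+\ell^{C_2}q^{2N_0Cs/m}\big)\,q^{-2|[P']|}.$$
Choose $m\ge4N_0C\log q/\delta$. For large $s$, the first factor is at most $e^{\delta s}$, and (5) follows. ∎
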